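\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}[1][Proof.]{\medskip\noindent\textbf{#1} }
\newcommand{\qed}{\hfill Q.E.D.\medskip}

\begin{document}

\title{Chaos in a nonlinear lattice at arbitrarily low temperature\\ in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that typical motions of the Klein Gordon lattice in dimension $d\ge3$ are exponentially unstable at low temperature $1/\beta$, for every value of the coupling and uniformly in the thermodynamic limit. Two copies of the system start from nearby data, each distributed according to the Gibbs measure. As $\beta\to\infty$, their correlation at any time $t=\beta^2\tau$ obeys a kinetic equation of Fisher--KPP type. As a consequence, a squared distance $\delta$ grows like $\delta e^{\alpha t/\beta^2}$, with an explicit $\alpha>0$, until the copies become independent, and a localized perturbation spreads with positive speed. The proof has two steps. The Liouville flow is approximated in $L^2$ by a branching evolution of Wick polynomials, and the generating functional of this evolution is computed.
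\end{abstract}

\section{Introduction}

Is the motion of a large anharmonic lattice ordered or chaotic when the energy per particle is small but fixed? The question goes back to the first attempts to explain the Fermi--Pasta--Ulam experiment. Izrailev and Chirikov \cite{IC} argued that the threshold of stochasticity disappears as the number of particles grows, while the computations of \cite{BSBL} suggested that it persists.

Perturbation theory in the thermodynamic limit has given results on the side of order. Carati and Maiocchi \cite{CM} constructed, for the weakly coupled Klein Gordon chain, an adiabatic invariant which lasts for a stretched exponential time. Further results of this kind are in \cite{GPP,MBC,DRH} and in the survey \cite{BCM}. They bound from below the relaxation time of certain observables. They do not say whether the motion is regular in the meantime. This depends on the small denominators, whose treatment is singled out in \cite{CM} as the main open problem.

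In this paper we determine the effect of the resonances on the stability of typical orbits, in dimension $d\ge3$. We show that they produce exponential instability, however low the temperature, and we compute its rate (Theorems~\ref{t:main} and~\ref{t:kin}). The result holds for any multiple of the time $\beta^2$, and so covers arbitrarily many $e$--foldings. It is not a statement about $t\to\infty$ at fixed $\beta$.

This behaviour has been predicted in physics. A Lyapunov exponent proportional to the square of the specific energy was found numerically in \cite{CLP}. Linear kinetic equations for the growth of perturbations were obtained formally in \cite{St,GSS}; see \cite{BBM} for classical spins. Aleiner, Faoro and Ioffe \cite{AFI} proposed a nonlinear equation of combustion type for the correlation of two copies of a quantum system. The rigorous kinetic theory of waves has concerned a single copy. The closest result is that of Lukkarinen and Spohn \cite{LS}, who obtained the damping of the equilibrium field covariance of the lattice Schr\"odinger equation, for $d\ge4$ and short kinetic times. Deng and Hani \cite{DH} derived the wave kinetic equation for long kinetic times in the continuum; for chains see \cite{VW,GLM}. We know of no earlier proof of exponential instability for Gibbs--typical data in an anharmonic lattice.

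As in \cite{CM,LS}, remainders are controlled by the invariance of the Gibbs measure, and as in \cite{LS} the inputs are summable cumulants and an integrable dispersive decay. We use the non--Gaussian Wick polynomials of \cite{LM}. Approximate solutions built degree by degree are familiar from stochastic equations \cite{CGT}. The link between high degree and sensitivity to noise comes from \cite{BKS}, and that between branching and the KPP equation from \cite{McK}. The new point is an operator estimate (Lemma~\ref{l:coll}) showing that phonons meet only at the moment they are created. It replaces the classification of Feynman diagrams.

The results are stated in Section~\ref{s:res}, and the scheme of the proof is given in Section~\ref{s:scheme}. The approximate solution is constructed in Section~\ref{s:con} and its error is estimated in Section~\ref{s:coll}. Section~\ref{s:corr} completes the proof of Theorem~\ref{t:main}. Section~\ref{s:kin} draws the consequences for instability, and Section~\ref{s:end} contains some comments. Two technical lemmas are proved in the appendices.

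\section{Instability estimate in the Klein Gordon lattice}\label{s:res}

Let $\Lambda=(\mathbb Z/N\mathbb Z)^d$, $d\ge3$, identified with a cube centred at the origin, and let
\begin{equation}\label{e:H}
H=H_0+\sum_{x\in\Lambda}\frac{q_x^4}4,\qquad H_0=\frac12|p|^2+\frac12\,q\cdot\Omega^2q,\qquad \Omega^2=1-\eps\Delta .
\end{equation}
Here $\Delta$ is the lattice Laplacian and $\eps>0$ is fixed, not necessarily small. For $d=1$ this is the model of \cite{CM}, up to a linear change of variables and the boundary conditions. The frequencies and group velocities are
$$
\omega(k)=\Big(1+2\eps\sum_{j=1}^d(1-\cos k_j)\Big)^{1/2},\qquad v(k)=\nabla\omega(k).
$$
We write $\dif k$ for the normalized measure on the torus $\mathbb T^d$.

Let $X=(q,p)$ be distributed according to the Gibbs measure $\mu\propto e^{-\beta H}$. We perturb $X$ once, in a way that preserves $\mu$. Let $\delta:\mathbb R^d\to[0,\infty)$ be smooth and constant outside a compact set, and let $M$ be multiplication by $\delta(x/\beta^2)$. We define $X'$ as the solution at $s=1$, starting from $X$, of
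\begin{equation}\label{e:noise}
\dif q=-M\nabla_qH\,\dif s+\sqrt{2M/\beta}\,\dif B,\qquad
\dif p=-\Omega M\Omega p\,\dif s+\Omega\sqrt{2M/\beta}\,\dif B',
\end{equation}
with independent Brownian motions $B,B'$. Then $X'$ has law $\mu$, and the relative squared size of $X'-X$ is of order $\delta$. From then on there is no noise: $X(t)$ and $X'(t)$ are the solutions of Hamilton's equations with data $X$ and $X'$.

The four--phonon resonances enter through the operator
$$
Q(\rho)(k)=\frac{3\pi}4\sum_{\sigma\in\{\pm1\}^3}\int\dif k_1\dif k_2\;
\delta_0\Big(\omega(k)-\sum_{i=1}^3\sigma_i\omega(k_i)\Big)\prod_{i=1}^3\frac{\rho(k_i)}{\omega(k_i)^2},
$$
where $\sum\sigma_ik_i=k$ and $\delta_0$ is the Dirac mass. For smooth $\rho$ its precise meaning is
\begin{equation}\label{e:Q}
Q(\rho)(k)=3\int_{\mathbb R}\Sigma^\rho_r(k)e^{-i\omega(k)r}\dif r,\qquad
\Sigma^\rho_r(k)=\sum_{x\in\mathbb Z^d}e^{-ik\cdot x}c^\rho_r(x)^3,
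\end{equation}
with $c_r^\rho(x)=\int\rho(k)\,\omega(k)^{-2}\cos(k\cdot x+\omega(k)r)\,\dif k$. By Lemma~\ref{l:Q}, $Q$ is given by a finite positive measure, and $\nu=Q(1)$ is continuous and strictly positive. The equation
\begin{equation}\label{e:kpp}
\partial_\tau\rho+v(k)\cdot\nabla_y\rho=Q(\rho)-\nu\rho,\qquad \rho(0,y,k)=e^{-\delta(y)\omega(k)^2},
\end{equation}
therefore has a unique continuous solution with $0\le\rho\le1$, smooth in $(\tau,y)$.

Finally, let $Y$ be the Gaussian field on $\mathbb Z^d$ with formal density $e^{-H_0}$, and let $z(k)=(\omega\hat q(k)+i\hat p(k))/\sqrt2$ be its normal modes. Given $\rho:\mathbb T^d\to[0,1]$, let $Y'$ have modes $\rho z+\sqrt{1-\rho^2}\,z''$, with $z''$ an independent copy of $z$. We write $\mathbf E_\rho$ for the expectation over $(Y,Y')$. The two fields coincide if $\rho=1$ and are independent if $\rho=0$.

\begin{theorem}[Correlation of two copies]\label{t:main}
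Let $\tau\ge0$ and $y\in\mathbb R^d$. Let $f,g$ be polynomials in finitely many coordinates, and let $f_\beta,g_\beta$ be their translates by $\lfloor\beta^2y\rfloor$. Then, uniformly in $N\ge\beta^3$,
$$
\lim_{\beta\to\infty}\mathbf E\Big[f_\beta\big(\sqrt\beta X(\beta^2\tau)\big)\,g_\beta\big(\sqrt\beta X'(\beta^2\tau)\big)\Big]
=\mathbf E_{\rho(\tau,y,\cdot)}\big[f(Y)g(Y')\big].
$$
\end{theorem}

Let $3K$ be the derivative of $Q$ at $\rho=1$, and let $\alpha$ be the top of the spectrum of $3K-\nu$ in $L^2(\omega^{-2}\dif k)$.

\begin{theorem}[Growth and spreading of the perturbation]\label{t:kin}
One has $0<2\min\nu\le\alpha\le2\max\nu$.

(i) There are $c,C>0$, depending only on $d$ and $\eps$, such that for constant $\delta\in(0,1]$ and all $\tau\ge0$, $k\in\mathbb T^d$,
$$
c\min\{1,\delta e^{\alpha\tau}\}\le1-\rho\le C\min\{1,\delta e^{\alpha\tau}\},\qquad \rho\le C(\delta e^{\alpha\tau})^{-c}.
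$$

(ii) Let $\delta\not\equiv0$ have compact support. Then $\rho=1$ if $y$ is at distance greater than $\tau\max|v|$ from the support, and there are $c,C>0$ such that $\rho\le Ce^{-c\tau}$ for $|y|\le c\tau$.
\end{theorem}

Thus a uniform perturbation makes the two copies locally independent at the time $\alpha^{-1}\beta^2\log(1/\delta)$, up to $O(\beta^2)$. A localized one does so inside a cone. We state two consequences, both uniform in $N\ge\beta^3$. The first concerns the squared distance
$$
D(t)=\frac{\beta}{2N^d}\,H_0\big(X(t)-X'(t)\big),
$$
which would be close to $1$ for independent copies.

\begin{corollary}\label{c:dist}
For constant $\delta\in(0,1]$ and any $\tau\ge0$, $D(\beta^2\tau)$ converges in probability to $\int(1-\rho(\tau,k))\dif k$. In particular, with probability tending to one,
$$
c\min\{1,\delta e^{\alpha\tau}\}\le D(\beta^2\tau)\le C\min\{1,\delta e^{\alpha\tau}\}.
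$$
\end{corollary}

\begin{corollary}\label{c:tan}
For the gradient with respect to the initial data one has, with $c>0$ independent of $\tau$,
$$
\liminf_{\beta\to\infty}\int\big|\nabla p_0(\beta^2\tau)\big|^2\dif\mu\ge c\,e^{\alpha\tau}.
$$
\end{corollary}

\noindent\textbf{Remark.} A bound on a second moment, as in Corollary~\ref{c:tan}, could be caused by rare orbits near a saddle. Corollary~\ref{c:dist} shows that the instability belongs to typical data.

\section{Scheme of the proof of Theorem~\ref{t:main}}\label{s:scheme}

We multiply $q$ and $p$ by $\sqrt\beta$ and put $\lambda=1/\beta$. The Hamiltonian becomes $|p|^2/2+U(q)$, with $U=q\cdot\Omega^2q/2+\lambda\sum q_x^4/4$, and the temperature becomes $1$. Let $e^{tL}$ be the unitary group induced by the flow on $L^2(\mu)$, and let $P$ be the transition operator of (\ref{e:noise}), a self--adjoint contraction. Then
\begin{equation}\label{e:ov}
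\mathbf E\big[\,\overline{f(X(t))}\,g(X'(t))\big]=\langle e^{tL}f,Pe^{tL}g\rangle_\mu .
\end{equation}
By polarization we may take $g=f$. The operator $P$ damps each factor of a Wick monomial. So we must find how the degree of $e^{tL}f$ grows.

We call the factors of a monomial phonons. To first order in $\lambda$, the nonlinearity splits one phonon into three, scatters two, or merges three into one. We keep the splitting and replace the other two processes by a friction. This gives a triangular system, whose solution we call $\psi(t)$. Lemma~\ref{l:coll} shows that scattering and merging act on $\psi(t)$ only through phonons which have just been created together. Merging then reproduces the friction, and scattering averages out. Hence $\psi(t)$ approximates $e^{tL}f$ in norm (Lemma~\ref{l:rem}). The same estimate gives the correlation (Lemma~\ref{l:gen}).

There are two auxiliary parameters. The friction is computed with a memory time $T$. An artificial damping of strength $\eta$ suppresses high degrees; it plays the role of the stopping rules of \cite{EY}. We let first $\lambda\to0$, then $T\to\infty$, and finally $\eta\to0$.

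Throughout, $\tau$ is fixed, $N\ge\lambda^{-3}$, all times are at most $(\tau+1)\lambda^{-2}$, and $\lambda$ is small depending on $T$. Constants may depend on $d,\eps,\delta,\tau,f,\eta$, but not on $\lambda$, $N$, the time or $T$. Dependence on $T$ is shown by a subscript. We write $o(1)$ for a quantity which vanishes as $\lambda\to0$ and then $T\to\infty$, uniformly in $N$ and in time. We put $\langle r\rangle=1+|r|$.

\section{Construction of the approximate solution}\label{s:con}

\subsection{Free phonons}

Put $\omega_\lambda^2=\Omega^2+3\lambda\int q_0^2\,\dif\mu$. Let $\hh$ be the space of complex linear functions of $(q,p)$. We give it the scalar product, antilinear on the left, of the Gaussian measure in which $q$ and $p$ have covariances $\omega_\lambda^{-2}$ and $1$. The orthonormal basis
$$
e_{\sigma,x}=\big((\omega_\lambda q)_x-i\sigma p_x\big)/\sqrt2,\qquad\sigma=\pm1,
$$
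identifies $\hh$ with $\ell^2(\Lambda)\otimes\mathbb C^2$. The harmonic generator $l$, given by $lq=p$ and $lp=-\omega_\lambda^2q$, is the Fourier multiplier $i\sigma\omega_\lambda(k)$. For $h\in\hh$ we write $h_x$ for its translate by $x$, and $|h|_1$ for its $\ell^1$ norm in this basis. The norms $|q_0|_1$ and $|p_0|_1$ are bounded.

\begin{lemma}\label{l:disp}
There are $C,\theta>0$ such that, for $|r|\le N$ and $g,h\in\hh$,
$$
|\langle g,e^{rl}h\rangle|\le C|g|_1|h|_1\langle r\rangle^{-1-2\theta}.
$$
The same holds on $\mathbb Z^d$ with $\lambda=0$, for all $r$.
\end{lemma}
The proof is in Appendix~\ref{a:disp}.

Let $\mathcal F$ be the symmetric Fock space over $\hh$, that is, the completed symmetric algebra. The operator $a^*(h)$ is multiplication by $h$, its adjoint $a(h)$ is a derivation, and $\Nn$ is the degree. For an operator $A$ on $\hh$, $\Gamma(A)$ applies $A$ to every factor, and $\dif\Gamma(A)$ applies it to one factor at a time. Put $L_0=\dif\Gamma(l)$. On degree $n$ one has
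\begin{equation}\label{e:bessel}
\begin{split}
\sum_x\|a(h_x)\psi\|^2&\le n\|\hat h\|_\infty^2\|\psi\|^2,\\
\Big\|\sum_xa^*(h_x)\chi_x\Big\|^2&\le(n+1)\|\hat h\|_\infty^2\sum_x\|\chi_x\|^2 ,
\end{split}
\end{equation}
and $\|\hat h\|_\infty\le|h|_1$. For $h=(h^1,\dots,h^j)$ we define
$$
a_h\psi=\big(a(h^1_x)\cdots a(h^j_x)\psi\big)_{x\in\Lambda}\in\ell^2(\Lambda;\mathcal F).
$$
This is the amplitude for finding $j$ phonons together.

For $\psi$ in $\mathcal F$ or in $\ell^2(\Lambda;\mathcal F)$, with components $\psi_n$ of degree $n$, put $\|\psi\|_\kappa=\sum_n(n!)^\kappa\|\psi_n\|$. We write $\psi=O(c)$ if $\|\psi\|_\kappa\le C_\kappa c$ for every $\kappa$. An operator $A$ is \emph{tame} if for every $\kappa$ there is $\kappa'$ such that $\|A\psi\|_\kappa\le C_\kappa\|\psi\|_{\kappa'}$. We write $A=O(c)$ if $A/c$ is tame.

\subsection{Wick polynomials}

Let $F(\xi)=\log\int e^{\xi\cdot q}\dif\mu$. Its derivatives at $0$ are the cumulants $\mathcal C_k(x_1,\dots,x_k)$, which vanish for odd $k$.

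\begin{lemma}\label{l:cum}
For $k\ge3$ one has $\sum_{x_2,\dots,x_k}|\mathcal C_k(x_1,\dots,x_k)|\le\lambda(Ck)^{Ck}$. For $k=2$ the same bound holds for $\mathcal C_2-\omega_\lambda^{-2}$.
\end{lemma}
The proof is in Appendix~\ref{a:cum}. Define a linear map $\W$ from the symmetric algebra to $L^2(\mu)$ by the identity of formal series
$$
\W\,e^{\xi\cdot q+\zeta\cdot p}=W_{\xi,\zeta}:=\exp\big(\xi\cdot q+\zeta\cdot p-F(\xi)-|\zeta|^2/2\big).
$$

\begin{lemma}\label{l:wick}
The map $\W$ extends to vectors $\phi,\psi=O(1)$, and for these the following hold.

(i) $\langle\W\phi,\W\psi\rangle_\mu=\langle\phi,\psi\rangle+O(\lambda)$.

(ii) $L\W\psi=\W\mathbf L\psi$, where $\mathbf L=L_0+\lambda(A_++A_0+A_-)+\lambda^2\mathbf R$ and
$$
A_+=-\sum_xa^*(q_x)^3a(p_x),\qquad A_0=-3\sum_xa^*(q_x)^2a(q_x)a(p_x),
$$
$$
A_-=-3\sum_xa^*(q_x)a(q_x)^2a(p_x).
$$
These operators and $\mathbf R$ are tame. Moreover $\mathbf R\psi=O(c)$ if $a_h\psi=O(c)$ uniformly over pairs $h$ with $|h^1|_1,|h^2|_1\le1$.

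(iii) $\|P\W\psi-\W\,\Gamma(e^{-\Omega M\Omega})\psi\|_\mu=O(\lambda)$.
\end{lemma}

\pf The $q$--dependent part of $\int W_{\xi,\zeta}W_{\xi',\zeta'}\dif\mu$ is $\exp(F(\xi+\xi')-F(\xi)-F(\xi'))$. So the scalar product of two Wick monomials is a sum of products of cumulants, over the partitions of their factors in which every block meets both monomials. By Schur's test, each block defines an operator between $\ell^2$ spaces whose norm is at most the $\ell^1$ norm of its cumulant. Pairings with the Gaussian covariance give the Fock scalar product. By Lemma~\ref{l:cum}, the rest is bounded by $\lambda(C(n+n'))^{C(n+n')}\|\phi_n\|\|\psi_{n'}\|$. This proves (i) and the extension.

Let $\langle\cdot\rangle_\xi$ be the mean in the measure tilted by $e^{\xi\cdot q}$. Integration by parts gives $\langle\nabla U\rangle_\xi=\xi$. Therefore
$$
LW=\big[\xi\cdot(p-\zeta)-\zeta\cdot(\nabla U-\langle\nabla U\rangle_\xi)\big]W .
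$$
Write $\partial_x=\partial/\partial\xi_x$ and $F_x=\partial_xF$. One has $(p-\zeta)W=\partial_\zeta W$ and $q_x^jW=(\partial_x+F_x)^jW$. Hence
\begin{equation}\label{e:force}
\begin{split}
&(\nabla U-\langle\nabla U\rangle_\xi)_xW\\
&\qquad=\big[(\Omega^2\partial)_x+\lambda\big(\partial_x^3+3F_x\partial_x^2+3(F_x^2+\partial_xF_x)\partial_x\big)\big]W .
\end{split}
\end{equation}
On the symmetric algebra, $\partial_x$ corresponds to $a^*(q_x)$, and the factors $\zeta_x$ and $(\omega_\lambda^{-2}\xi)_x$ correspond to $a(p_x)$ and $a(q_x)$, with creators on the left. The constant term of $\partial_xF_x$ completes $\Omega^2$ to $\omega_\lambda^2$. Replacing $F_x$ by $(\omega_\lambda^{-2}\xi)_x$ in the other terms gives $A_+,A_0,A_-$.

By Lemma~\ref{l:cum}, what remains is $\lambda^2$ times a sum of terms of the following form. Each contains a creator at $x$, the annihilator $a(p_x)$ and $k\ge1$ further annihilators, with a kernel of $\ell^1$ norm at most $(Ck)^{Ck}$. Only $k<n$ contributes on degree $n$. So (\ref{e:bessel}) gives the assertions on $\mathbf R$. The identity in (ii) extends from polynomials because $L$ is closed.

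The generator of (\ref{e:noise}) multiplies $W$ by
$$
-M\xi\cdot(\nabla U-\langle\nabla U\rangle_\xi)-\Omega M\Omega\zeta\cdot(p-\zeta).
$$
By (\ref{e:force}) it corresponds to $-\dif\Gamma(\Omega M\Omega)+O(\lambda)$. Duhamel's formula gives (iii).\qed

\subsection{The branching evolution}

Put $c_r(x)=\langle q_x,e^{rl}q_0\rangle$ and $\Sigma_r(k)=\sum_xe^{-ik\cdot x}c_r(x)^3$. The friction $\gamma$ is the Fourier multiplier on $\hh$ with symbol
\begin{equation}\label{e:gamma}
\gamma_\sigma(k)=-\frac{3i\sigma}{\omega_\lambda(k)}\int_0^T\partial_r\Sigma_r(k)\,e^{-i\sigma\omega_\lambda(k)r}\dif r .
\end{equation}
Since $\|c_r\|_2$ and $\|\partial_rc_r\|_2$ are bounded, Lemma~\ref{l:disp} gives $|\Sigma_r|+|\partial_r\Sigma_r|\le C\langle r\rangle^{-1-2\theta}$. So $\|\gamma\|\le C$. Integrating by parts and using that $\Sigma_r$ is real, we get
\begin{equation}\label{e:nu}
2\,\mathrm{Re}\,\gamma_\sigma(k)=\nu(k)+o(1).
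\end{equation}

Let $S_r=e^{r(l-\lambda^2\gamma)}$, so that $\|S_r\|\le C$. The norm of $e^{-\lambda^2r\gamma}$ on $\ell^1$ is at most $e^{C_T\lambda^2r}$. For small $\lambda$ this is at most $2$ if $r\le1/\lambda$, and at most $r^\theta$ otherwise. Hence
\begin{equation}\label{e:disp}
|\langle g,S_rh\rangle|\le C|g|_1|h|_1\langle r\rangle^{-1-\theta}.
\end{equation}

For $j=0,2,3$ let $U_j(t)$ be the evolution generated by
$$
G_j=L_0-\lambda^2\dif\Gamma(\gamma)-\eta\lambda^2e^{\sqrt{\Nn+j}}+\lambda A_+ .
$$
Since $A_+$ raises the degree by two, $U_j(t)$ is defined degree by degree. It acts componentwise on $\ell^2(\Lambda;\mathcal F)$. We fix an element $f$ of the symmetric algebra, involving finitely many coordinates, and set
$$
\psi(t)=U_0(t)f .
$$
The next lemma is a form of Kato smoothing \cite{Ka}.

\begin{lemma}\label{l:kato}
Let $|h^i|_1\le1$, let $\chi(t)\in\ell^2(\Lambda;\mathcal F)$ have degree $n$, and let the interval of integration have length at most $N$. Then
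$$
\Big\|\int e^{-tL_0}\sum_xa^*(h^1_x)a^*(h^2_x)a^*(h^3_x)\chi_x(t)\,\dif t\Big\|^2\le C(n+3)^3\int\|\chi(t)\|^2\dif t .
$$
\end{lemma}

\pf Up to the factor $(n+3)^3$, it suffices to bound the corresponding tensor before symmetrization. Its squared norm is
$$
\iint\sum_{x,z}\prod_{i=1}^3\langle h^i_x,e^{(t-t')l}h^i_z\rangle\;\langle e^{-tL_0}\chi_x(t),e^{-t'L_0}\chi_z(t')\rangle\,\dif t\,\dif t' .
$$
As a function of $x-z$, one factor of the product is bounded by $C\langle t-t'\rangle^{-1-\theta}$, and the other two are bounded in $\ell^2$. The kernel is thus integrable in space and time, and Young's inequality applies.\qed

\begin{lemma}\label{l:tame}
The operators $U_j(t)$ are tame. In particular $\psi(t)=O(1)$.
\end{lemma}

\pf Let $G'=G_j-\lambda A_+$. On degree $n$,
$$
\|e^{tG'}\|\le\exp\big(\lambda^2t(Cn-\eta e^{\sqrt n})\big)\le C .
$$
Let $\phi(t)$ have degree $n-2$, and put $b=\eta\lambda^2e^{\sqrt{n+j}}$. By Lemma~\ref{l:kato} and (\ref{e:bessel}), the vector
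$$
w(t)=\lambda\int_0^te^{(t-t')(L_0-b)}A_+\phi(t')\,\dif t'
$$
satisfies $\|w\|^2\le Cn^4\lambda^2b^{-1}\sup\|\phi\|^2$. Replacing $L_0-b$ by $G'$ changes it by $-\lambda^2\int_0^te^{(t-t')G'}\dif\Gamma(\gamma)w(t')\dif t'$. So in the Duhamel series for $U_j$, the step from degree $n-2$ to degree $n$ costs a factor at most $Cn^3e^{-\sqrt n/2}$. For each $\kappa$ one has $Cn^{3+2\kappa}e^{-\sqrt n/2}\le1/2$ for all but finitely many $n$. Hence $U_j(t)$ is bounded in $\|\cdot\|_\kappa$.\qed

\section{Estimate of the collisions}\label{s:coll}

We denote by $\mathcal E(t)$ any vector of the form
$$
O(\lambda T^{-\theta})+O_T\big(\lambda^2+\langle t\rangle^{-1-\theta}\big).
$$
Note that $\lambda\int_0^t\|\mathcal E(t')\|_\kappa\dif t'=o(1)$.

\begin{lemma}\label{l:coll}
Let $j=2$ or $3$, and $h=(h^1,\dots,h^j)$ with $|h^i|_1\le1$. Then, uniformly in $h$,
\begin{equation}\label{e:pair}
a_h\psi(t)=O\big(\lambda+\langle t\rangle^{-1-\theta}\big).
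\end{equation}
More precisely, $a_h\psi(t)=\lambda B_h\psi(t)+\mathcal E(t)$, where
\begin{equation}\label{e:B}
(B_h)_x=-6\int_0^T\sum_z\prod_{i=1}^j\langle h^i_x,e^{rl}q_z\rangle\;a^*(e^{rl}q_z)^{3-j}\,a(e^{rl}p_z)\,\dif r .
\end{equation}
\end{lemma}

\pf Let $g(r)=(S_r^*h^1,\dots,S_r^*h^j)$. We use $[a(h),\dif\Gamma(A)]=a(A^*h)$ and $a_g\Nn=(\Nn+j)a_g$. They show that $\phi(t')=a_{g(t-t')}\psi(t')$ solves
$$
\partial_{t'}\phi=G_j\phi+\lambda[a_{g(t-t')},A_+]\psi(t').
$$
Therefore
\begin{equation}\label{e:duh}
a_h\psi(t)=U_j(t)a_{g(t)}f+\lambda\int_0^tU_j(r)\,[a_{g(r)},A_+]\,\psi(t-r)\,\dif r .
\end{equation}
The first term is $O(\langle t\rangle^{-1-\theta})$. Indeed, $a_{g(t)}f$ is a finite sum of terms with $j\ge2$ contractions. We bound one of them by (\ref{e:disp}) and another in $\ell^2$.

Put $J_i(x-z)=\langle g^i_x(r),q_z\rangle$. Then $\|J_i\|_\infty\le C\langle r\rangle^{-1-\theta}$ and $\|J_i\|_2\le C$. After normal ordering, the $x$--component of the commutator is a combination of the terms
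\begin{equation}\label{e:terms}
\sum_zJ_I(x-z)\,a^*(q_z)^{3-|I|}\,a(p_z)\prod_{i\notin I}a(g^i_x),\qquad J_I=\prod_{i\in I}J_i ,
\end{equation}
with $\emptyset\ne I\subset\{1,\dots,j\}$. We estimate them by (\ref{e:bessel}), omitting powers of the degree.
\begin{itemize}
\item If $|I|<j$, a creator at $z$ and an annihilator at $x$ are left. The creator turns the sum over $z$ into a sum of squares. The annihilators make this square summable in both $x$ and $z$. The bound is $\|J_I\|_\infty$.
\item If $|I|=j=2$, a creator at $z$ is still left, and the bound is $\|J_I\|_2$.
\item If $|I|=j=3$, the term is a convolution, and the bound is $\|J_I\|_1$.
\end{itemize}
Each bound is at most $C\langle r\rangle^{-1-\theta}$. (A similar decay for overlapping clusters is used in many--body scattering \cite{IO}.) With Lemma~\ref{l:tame} this proves (\ref{e:pair}). It also shows that the part $r>T$ of (\ref{e:duh}) is $O(\lambda T^{-\theta})$.

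The second assertion is trivial for $t\le T$, so let $r\le T\le t$. Then $\|J_I\|_1$ and $|g^i|_1$ are at most $C_T$. If $|I|<j$, then for each fixed value of $z-x$ the term (\ref{e:terms}) contains a pair $a(p_z)a(g^i_x)$ acting on $\psi(t-r)$. By (\ref{e:pair}) it contributes $O_T(\lambda^2+\lambda\langle t\rangle^{-1-\theta})$.

The term with $|I|=j$ has coefficient $-6$. In it we replace $U_j(r)$ by $e^{rL_0}$, $S_r$ by $e^{rl}$, and $\psi(t-r)$ by $e^{-rL_0}\psi(t)$. Since $G_j-L_0=O(\lambda)$, this changes (\ref{e:duh}) by $O_T(\lambda^2)$. The result is (\ref{e:B}).\qed

\begin{lemma}\label{l:avg}
Let $B=O_T(1)$ be an operator, possibly with a Lipschitz dependence on $\lambda^2t$. Suppose that, for $R=\lambda^{-1/2}$,
$$
\bar B:=\frac1R\int_0^Re^{-rL_0}Be^{rL_0}\dif r=O_T(R^{-1/2}).
$$
Then both $\lambda^2\int_0^te^{(t-t')L}\W B\psi(t')\dif t'$ and $\lambda^2\int_0^t\langle\psi,B\psi\rangle\dif t'$ are $o(1)$.
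\end{lemma}

\pf Shift $t'$ by $r\in[0,R]$ in the integrand. This changes either expression by $O_T(\lambda^2R)$. One has $\psi(t'+r)=e^{rL_0}\psi(t')+O(\lambda R)$. By Lemma~\ref{l:wick}, also $e^{-rL}\W=\W e^{-rL_0}+O(\lambda R)$ on vectors $O(1)$. Averaging over $r$ thus replaces $B$ by $\bar B$, with a total error $O_T(\lambda R)$.\qed

Call an operator $m$ on $\hh$ \emph{off--diagonal} if it exchanges $\sigma=1$ and $\sigma=-1$. The spectra of $l$ on these two subspaces are at distance at least $2$. So $m=[l,m']$ with $\|m'\|\le C\|m\|$, and
\begin{equation}\label{e:off}
\Big\|\frac1R\int_0^Re^{-rl}me^{rl}\dif r\Big\|\le C\|m\|/R .
\end{equation}

\begin{lemma}\label{l:rem}
One has
$$
\|e^{tL}\W f-\W\psi(t)\|_\mu\le\eta\lambda^2\int_0^t\|e^{\sqrt\Nn}\psi(t')\|\,\dif t'+o(1).
$$
\end{lemma}

\pf The difference equals $\int_0^te^{(t-t')L}\W(\mathbf L-G_0)\psi(t')\dif t'$, and
$$
\mathbf L-G_0=\lambda A_0+\lambda A_-+\lambda^2\dif\Gamma(\gamma)+\lambda^2\mathbf R+\eta\lambda^2e^{\sqrt\Nn}.
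$$
By unitarity and Lemma~\ref{l:wick}(i), the last term gives the stated bound. The term with $\mathbf R$ gives $o(1)$, by (\ref{e:pair}) and Lemma~\ref{l:wick}(ii).

By Lemma~\ref{l:coll}, $A_0\psi=\lambda B\psi+\mathcal E$ with
$$
B=-3\sum_xa^*(q_x)^2(B_{(q_0,p_0)})_x .
$$
This is a superposition, of total weight at most $C_T$, of operators with three creators and one annihilator at translates of fixed $\ell^1$ vectors. Lemma~\ref{l:kato} gives $\bar B=O_T(R^{-1/2})$, so Lemma~\ref{l:avg} applies.

Finally we use $\langle p_x,e^{rl}q_z\rangle=-\partial_rc_r(x-z)$. Lemma~\ref{l:coll} gives $A_-\psi=\lambda\,\dif\Gamma(m_0)\psi+\mathcal E$, with
$$
m_0=-6\int_0^T\sum_{x,z}\partial_r(c_r^3)(x-z)\,|q_x\rangle\langle e^{rl}p_z|\,\dif r .
$$
In the basis $e_{\sigma,x}$, the Fourier transforms of $q_0$ and $p_0$ are $1/(\sqrt2\,\omega_\lambda)$ and $i\sigma/\sqrt2$. So the $(\sigma,\sigma')$ entry of the symbol of $m_0$ is
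$$
\frac{3i\sigma'}{\omega_\lambda}\int_0^T\partial_r\Sigma_r\,e^{-i\sigma'\omega_\lambda r}\dif r .
$$
By (\ref{e:gamma}), $m_0+\gamma$ is off--diagonal. Its contribution is $o(1)$ by (\ref{e:off}) and Lemma~\ref{l:avg}.\qed

\section{Estimate of the correlation}\label{s:corr}

\subsection{The generating functional}

Let $b(y,k)$ be smooth and independent of $y$ outside a compact set. Let $\Op(b)$ be the operator with the periodized kernel $\int b(\lambda^2x,k)e^{ik\cdot(x-z)}\dif k$. Expanding in Fourier series in $k$ and by Taylor's formula in $y$, one finds, in operator norm,
\begin{equation}\label{e:symb}
\begin{gathered}
\Op(b)\Op(b')=\Op(bb')+O(\lambda^2),\qquad \Op(b)^*=\Op(\bar b)+O(\lambda^2),\\
[\Op(b),\omega_\lambda]=i\lambda^2\Op(v\cdot\nabla_yb)+O(\lambda^3).
\end{gathered}
\end{equation}
Taking smooth square roots shows that, for real $b$, the self--adjoint part of $\Op(b)$ lies between $\inf b-o(1)$ and $\sup b+o(1)$.

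Now let $b(s,y,k)$, $0\le s\le\tau$, be a smooth family of real symbols; constants may depend on it. Let $\varrho_s$ be the self--adjoint part of the operator which acts as $\Op(b(s,y,\sigma k))$ on the component $\sigma$. Put
$$
\Phi(s)=\langle\psi,\Gamma(\varrho_s)\psi\rangle,\qquad\psi=\psi(s/\lambda^2).
$$
Let $\Gamma'(\varrho;m)$ be the derivative of $\Gamma$ at $\varrho$ in the direction $m$. It applies $m$ to one factor and $\varrho$ to all the others. Thus $\Gamma'(\varrho;|g\rangle\langle h|)=a^*(g)\Gamma(\varrho)a(h)$.

\begin{lemma}\label{l:gen}
Let $e=\partial_sb-v\cdot\nabla_yb+Q(b)-\nu b$. There are self--adjoint operators $E_s$, with $\inf e-o(1)\le E_s\le\sup e+o(1)$, such that for $s_1\le\tau$
$$
\Phi(s_1)-\Phi(0)=\int_0^{s_1}\big\langle\psi,\big[\Gamma'(\varrho_s;E_s)-2\eta e^{\sqrt\Nn}\Gamma(\varrho_s)\big]\psi\big\rangle\dif s+o(1).
$$
\end{lemma}

\pf The equation for $\psi$ gives
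\begin{align*}
\Phi'(s)={}&\big\langle\psi,\Gamma'\big(\varrho;\partial_s\varrho+\lambda^{-2}[\varrho,l]-\gamma^*\varrho-\varrho\gamma\big)\psi\big\rangle\\
&-2\eta\langle\psi,e^{\sqrt\Nn}\Gamma(\varrho)\psi\rangle+2\lambda^{-1}\mathrm{Re}\,\langle A_+^*\Gamma(\varrho)\psi,\psi\rangle .
\end{align*}
By (\ref{e:symb}) and (\ref{e:nu}), the direction in the first line has, up to $o(1)$, the symbol $\partial_sb-v\cdot\nabla_yb-\nu b$ evaluated at $\sigma k$.

For the last term, write
$$
A_+^*\Gamma(\varrho)=-\sum_xa^*(p_x)\,\Gamma(\varrho)\,a(\varrho q_x)^3 .
$$
The coefficients of $\varrho q_x$ on $e_{\sigma,x+z}$ are bounded, uniformly in $x$, by a summable function of $z$. So Lemma~\ref{l:coll} applies term by term. It gives $A_+^*\Gamma(\varrho)\psi=\lambda\Gamma'(\varrho;m)\psi+\mathcal E$, with
$$
m=6\int_0^T\sum_{x,z}\langle\varrho q_x,e^{rl}q_z\rangle^3\,|p_x\rangle\langle e^{rl}p_z|\,\dif r .
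$$
As $\lambda\to0$ at fixed $T$, the kernel $\langle\varrho q_x,e^{rl}q_z\rangle$ may be replaced by $c_r^{\,b(s,\lambda^2x,\cdot)}(x-z)$. Thus $m$ has, up to $o(1)$, the matrix symbol
$$
3\sigma\sigma'\int_0^T\Sigma^{\,b(s,y,\cdot)}_r(k)\,e^{-i\sigma'\omega(k)r}\dif r .
$$
Both $\Sigma^b_{-r}(k)$ and $\Sigma^b_r(-k)$ are the complex conjugate of $\Sigma^b_r(k)$. Hence, by (\ref{e:Q}), the diagonal part of $m+m^*$ has a smooth symbol which tends uniformly to $Q(b)(\sigma k)$ as $T\to\infty$. We add this diagonal part to the direction in the first line and call the sum $E_s$.

The off--diagonal part contributes $o(1)$ by Lemma~\ref{l:avg}. Its hypothesis follows from (\ref{e:off}) and from $e^{-rl}\varrho e^{rl}=\varrho+O(\lambda^2r)$.\qed

\subsection{Proof of Theorem~\ref{t:main}}

We first bound the degree, independently of $\eta$. Take $b=1+e^{-6s\max\nu}$, so that $\varrho_s$ is a number in $(1,2]$. Then
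$$
e=-6(b-1)\max\nu+\nu\,b(b+1)(b-1)\le0 ,
$$
and Lemma~\ref{l:gen} gives $\Phi(s)\le\Phi(0)+o(1)$. Thus, for $t\le\tau\lambda^{-2}$,
\begin{equation}\label{e:mom}
\sum_n\big(1+e^{-6\tau\max\nu}\big)^n\|\psi_n(t)\|^2\le\langle f,2^\Nn f\rangle+o(1).
\end{equation}
In the rest of the proof, $C_*$ denotes constants independent of $\eta$ and $b$. By (\ref{e:mom}), $\|e^{\sqrt\Nn}\psi(t)\|\le C_*+o(1)$. Lemma~\ref{l:rem} then gives
\begin{equation}\label{e:appr}
\|e^{tL}\W f-\W\psi(t)\|_\mu\le C_*\eta+o(1).
\end{equation}

Next fix $\zeta>0$. Let $b(s,y,\cdot)$ be the convolution of $\rho(\tau-s,y,\cdot)$ with a Fej\'er kernel. Then $0\le b\le1$. The functions $\rho$, $\partial_\tau\rho$, $\nabla_y\rho$ are uniformly continuous, and $Q$ is continuous in the sup norm. So by (\ref{e:kpp}) we can choose the kernel so that $|e|\le\zeta$ and $|b-\rho(\tau-s)|\le\zeta$. Lemma~\ref{l:gen} and (\ref{e:mom}) give
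$$
|\Phi(\tau)-\Phi(0)|\le C_*(\zeta+\eta)+o(1).
$$
By (\ref{e:symb}) and Duhamel's formula, $e^{-\Omega M\Omega}=\Op(e^{-\delta\omega^2})+O(\lambda^2)$. This is within $\zeta+o(1)$ of $\varrho_\tau$. Combining these facts with (\ref{e:mom}), (\ref{e:appr}) and Lemma~\ref{l:wick}(i),(iii), we obtain for $t=\tau\lambda^{-2}$
$$
\big|\langle e^{tL}\W f,Pe^{tL}\W f\rangle_\mu-\langle f,\Gamma(\varrho_0)f\rangle\big|\le C_*(\zeta+\eta)+o(1).
$$

All these estimates are uniform under translations of $f$. If $f$ is placed at $\lfloor\lambda^{-2}y\rfloor$, then $\varrho_0$ acts on its factors as the multiplier $b(0,y,\sigma k)$, up to $o(1)$. The left--hand side does not depend on $T$ or $\eta$. We let $\lambda\to0$, $T\to\infty$, and then $\eta,\zeta\to0$. The limit of (\ref{e:ov}) for the observable $\W f$ is therefore $\langle f,\Gamma(\rho(\tau,y,\sigma k))f\rangle$, computed at $\lambda=0$ on $\mathbb Z^d$. By Wick's rule this is the expectation $\mathbf E_{\rho(\tau,y,\cdot)}$ for the Gaussian Wick polynomial with kernel $f$.

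Finally, every fixed polynomial is a Gaussian Wick polynomial for some $f$. By Lemma~\ref{l:cum} it differs from $\W f$ by $o(1)$ in $L^2(\mu)$. Since $e^{tL}$ and $P$ are contractions, the theorem follows.\qed

\section{Relation between the kinetic equation and instability times}\label{s:kin}

\subsection{The collision operator}

The following lemma uses only Lemma~\ref{l:disp}.

\begin{lemma}\label{l:Q}
There are finite positive symmetric measures $\Pi_k$ on $(\mathbb T^d)^3$, weakly continuous in $k$, such that $Q(\rho)(k)=\int\rho(k_1)\rho(k_2)\rho(k_3)\,\dif\Pi_k$. The operator $Kw(k)=\int w(k_1)\,\dif\Pi_k$ has the following properties.

(a) It is compact from $L^2$ to $C(\mathbb T^d)$, symmetric in $L^2(\omega^{-2}\dif k)$, and commutes with $k\mapsto-k$.

(b) If $v(k_1)\ne v(k_0)$, there are $c>0$ and a neighbourhood $V$ of $k_1$ such that $Kw(k)\ge c\int_Vw$ for all $w\ge0$ and all $k$ near $k_0$.
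\end{lemma}

\pf For smooth $\rho_i$, Lemma~\ref{l:disp} gives $\|c_r^{\rho_1}c_r^{\rho_2}c_r^{\rho_3}\|_1\le C\langle r\rangle^{-1-\theta}$. So the trilinear form of (\ref{e:Q}) converges absolutely and is continuous in $k$. Inserting $e^{-\zeta|r|}$ replaces $\delta_0$ by a Lorentzian. This gives positive measures of bounded mass, which converge weakly as $\zeta\to0$. The symmetries hold for each $\zeta$ and pass to the limit.

Next, $\|c_r^wc_r^1c_r^1\|_1\le C\|w\|_2\langle r\rangle^{-1-\theta}$. So $K$ is a norm limit of its truncations in $r$, which map $L^2$ boundedly into Lipschitz functions. This proves (a).

For (b), take $\sigma=(-,+,+)$. The function
$$
\omega(k)+\omega(k_1)-\omega(k_2)-\omega(k+k_1-k_2)
$$
vanishes at $k_2=k$, where its gradient in $k_2$ is $v(k_1)-v(k)$. The coarea formula in $k_2$ gives the bound.\qed

Since $v$ is analytic and not constant, (b) applies to a dense set of $k_1$. Hence $Kw>0$ everywhere if $w\ge0$ is continuous and not identically zero. In particular $\nu=K1>0$. Using (b) at both $k_1$ and $-k_1$, and compactness, we also get
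\begin{equation}\label{e:even}
w\ge0,\quad w(k)+w(-k)\ge1\ \text{for all }k\quad\Longrightarrow\quad Kw\ge c>0 .
\end{equation}

\subsection{Proof of Theorem~\ref{t:kin}}

The operator $\mathcal A=3K-\nu$ has negative essential spectrum, and $\mathcal A1=2\nu>0$. So $\alpha$ is a positive eigenvalue. By the variational principle it has an eigenfunction $\varphi\ge0$. Since $\varphi=3K\varphi/(\alpha+\nu)$, this function is continuous and strictly positive. The identity $\alpha\langle\varphi,1\rangle=\langle\varphi,2\nu\rangle$ gives the bounds on $\alpha$. Comparing $1$ with $\varphi$, we find $ce^{\alpha\tau}\le e^{\tau\mathcal A}1\le Ce^{\alpha\tau}$.

The function $w=1-\rho$ solves
\begin{equation}\label{e:w}
(\partial_\tau+v\cdot\nabla_y+\nu)w=\int\Big(1-\prod_{i=1}^3(1-w(k_i))\Big)\dif\Pi_k .
\end{equation}
The right--hand side is monotone in $w\in[0,1]$ and is at least $Kw$. It lies between $3Kw-3\nu\|w\|_\infty^2$ and $3Kw$. The integral form of (\ref{e:w}) along characteristics gives a comparison principle and propagation with speed at most $\bar v=\max|v|$. The latter is the first assertion of (ii).

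Moreover, the solution of $\dot R=-(R-R^3)\min\nu$ is a supersolution of (\ref{e:kpp}). Hence, for each $a>0$,
\begin{equation}\label{e:sat}
\begin{gathered}
w(\tau_1)\ge a\ \text{on the ball }B(y,\bar vs)\text{, for all }k\\
\Longrightarrow\quad w(\tau_1+s,y,k)\ge\max\{a,\,1-C_ae^{-s\min\nu}\}.
\end{gathered}
\end{equation}

\emph{Part (i).} Initially $c\delta\le w\le C\delta$. Comparison with the linear equation gives $w\le C\delta e^{\alpha\tau}$. Duhamel's formula then gives $w\ge c\delta e^{\alpha\tau}-C(\delta e^{\alpha\tau})^2$. This proves the claim as long as $\delta e^{\alpha\tau}$ is below a small constant. For later times it follows from (\ref{e:sat}).

\emph{Part (ii).} We follow the iteration method of \cite{We}. Let $\mathcal P_\tau$ be the positive semigroup of $\partial_\tau u+v\cdot\nabla_yu=\mathcal Au$. Write $B_R$ for the ball of radius $R$ about the origin.

First, positivity spreads. Suppose that continuous nonnegative data are positive at $y_0$ for all $k$. The range of $v$ contains a ball $B_{v_0}$, because $\omega$ has a nondegenerate minimum. If $|y-y_0|<v_0\tau$, free flight makes the solution positive at $(\tau,y,k_1)$ for some $k_1$. One collision then makes it positive at $(\tau,y,k)$ for all $k$. This holds both for (\ref{e:w}) and for $\mathcal P_\tau$.

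Next, let $n$ be a unit vector and $u_\tau=\mathcal P_\tau\mathbf 1_{\{y\cdot n\le0\}}$. This is a nonincreasing function of $y\cdot n$. The symmetry $(y,k)\mapsto(-y,-k)$ gives
$$
u_\tau(y,k)+u_\tau(y,-k)\ge e^{\tau\mathcal A}1\ge ce^{\alpha\tau}\qquad\text{for }y\cdot n\le0 .
$$
By (\ref{e:even}) and Duhamel's formula, $u_{\tau+1}\ge ce^{\alpha\tau}$ for $y\cdot n\le-\bar v$ and all $k$. By the spreading of positivity, after a further fixed time the same bound, with a smaller $c$, holds for $y\cdot n\le2$. So there is $\tau_0$, independent of $n$, such that $u_{\tau_0}\ge2$ for $y\cdot n\le2$.

Take $R\ge1+(\bar v\tau_0)^2$. If $y=|y|n\in B_{R+1}$, then $B_R$ contains all $y'$ with $|y'-y|\le\bar v\tau_0$ and $(y'-y)\cdot n\le-2$. By finite speed of propagation,
$$
\mathcal P_{\tau_0}\mathbf 1_{B_R}\ge2\quad\text{on }B_{R+1}.
$$
The solution of (\ref{e:w}) with data $a\mathbf 1_{B_R}$ equals $a\mathcal P_{\tau_0}\mathbf 1_{B_R}+O(a^2)$ at time $\tau_0$. For small $a$ it is thus at least $a$ on $B_{R+1}$.

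By the spreading of positivity, $w(\tau_1)\ge a$ on $B_R$ for some $\tau_1$ and some small $a>0$. Translation invariance and induction give $w(\tau_1+j\tau_0)\ge a$ on $B_{R+j}$. Now apply (\ref{e:sat}), with $s$ a small fixed fraction of $\tau$.\qed

\subsection{Proof of the corollaries}

For constant $\delta$, the joint law of the two copies is translation invariant, and $D$ is the spatial average of a local quadratic polynomial. Its $L^2$ distance from $\int(1-\rho)\dif k$ is at most that of the average over one fixed cube. By Theorem~\ref{t:main}, the latter converges to the corresponding quantity for $(Y,Y')$. This tends to zero as the cube grows, since the Gaussian pair has a bounded spectral density. Corollary~\ref{c:dist} follows, using Theorem~\ref{t:kin}(i).

Let $u=p_0(\beta^2\tau)$ in the rescaled variables; the rescaling does not change its gradient. The spectral theorem for the generator of (\ref{e:noise}) gives
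$$
\langle u,(1-P)u\rangle_\mu\le\delta\int\big(|\nabla_qu|^2+|\Omega\nabla_pu|^2\big)\dif\mu .
$$
The left--hand side tends to $\int(1-\rho)\dif k$. The choice $\delta=e^{-\alpha\tau}$ gives Corollary~\ref{c:tan}.\qed

\section{Conclusions}\label{s:end}

We have shown that, for $d\ge3$, lowering the temperature of the Klein Gordon lattice does not lead to stable motion in the thermodynamic limit. It only slows down the instability, whose rate for the squared distance is $\alpha/\beta^2$.

The positivity of $\alpha$ uses only collisions of two phonons into two. For $\eps<2/d$ one has $\max\omega<3\min\omega$, so these are the only four--phonon resonances, and they preserve the phonon number. That number is the quantity underlying the adiabatic invariants of \cite{CM,GPP}. Thus the mechanism which protects such an invariant does not prevent chaos on a much shorter time scale.

Two problems remain open. The chain and the planar lattice are not covered, because their dispersive decay is not integrable and the proof of Lemma~\ref{l:coll} fails. Also, we let $\beta\to\infty$ before $\tau\to\infty$. Positivity of the asymptotic Lyapunov exponent, or of the Kolmogorov--Sinai entropy, at a fixed temperature does not follow from our estimates.

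\appendix
\section{Proof of Lemma~\ref{l:disp}}\label{a:disp}

For $d=3,4$, with unit mass and coupling, the sharp rates are due to Cuenin and Ikromov \cite{CI}. We need a weaker rate, uniformly in the mass, and we follow their analysis of the Hessian. In this appendix $\omega^2=m+2\eps\sum_j(1-\cos k_j)$, with $m$ in a compact subset of $(0,\infty)$. It suffices to prove
$$
\Big|\int e^{ir(\omega(k)-u\cdot k)}\dif k\Big|\le C\langle r\rangle^{-1-2\theta}\qquad\text{for }ru\in\mathbb Z^d .
$$
Indeed, the kernel decays faster than any power of $|x|$ for $|x|\ge C|r|$. So for $|r|\le N$ its periodization obeys the same bound, provided $\theta\le1/2$. Freezing $d-3$ variables only changes $m$, so we may take $d=3$.

By compactness we may work near a critical point of the phase, for parameters near fixed values of $(m,u)$. Put $c_j=\cos k_j$ and $s_j=\sin k_j$. The Hessian is proportional to
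$$
\mathrm{diag}(c_j)-\eps\,\omega^{-2}s\otimes s .
$$
It has rank at least two unless all $c_j$ vanish. This is clear if no $c_j$ vanishes. If $c_i=0\ne c_j$, the principal minor with indices $i,j$ is $-\eps\omega^{-2}c_j\ne0$. In rank three, stationary phase gives $r^{-3/2}$.

In rank two, stationary phase in two variables gives $r^{-1}$ times an integral in one variable, with an analytic phase. This phase is not constant. Otherwise there would be a curve on which $\eps\sin k_j=u_j\omega$ for all $j$. On such a curve $\omega$ cannot be constant, and so
$$
\omega^2=m+6\eps-2\sum_j\pm\sqrt{\eps^2-u_j^2\omega^2}
$$
for $\omega$ in an interval. This is impossible, since the analytic continuation of the right--hand side grows at most linearly. Some derivative of order $j\ge2$ of the phase is therefore nonzero. Van der Corput's lemma gives a further factor $r^{-1/j}$, uniformly for nearby parameters.

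If all $c_j$ vanish, the rank is one, and one variable gives $r^{-1/2}$. Put $\xi_j=s_j\,\delta k_j$, where $\delta k$ is the displacement from the critical point. The kernel of the Hessian is $\sum\xi_j=0$. On it, the cubic part of the phase is a nonzero multiple of $\sum\xi_j^3=3\xi_1\xi_2\xi_3$. We now use the following known estimate \cite{Du}. If a phase in two variables has a critical point with zero Hessian, and its cubic part is a product of three pairwise independent real linear forms (type $D_4$), then the localized integral is $O(r^{-2/3})$, uniformly in any smooth family of nearby phases. The total is $r^{-7/6}$.\qed

\section{Proof of Lemma~\ref{l:cum}}\label{a:cum}

Bounds of this type are obtained by cluster expansion in \cite{APS}. We use stochastic quantization, in the spirit of \cite{SZZ}. Let $q(s)$ solve
$$
\dif q=(\xi-\Omega^2q-\lambda q^3)\,\dif s+\sqrt2\,\dif B ,
$$
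with $q(0)$ distributed according to $\mu$. By strict convexity of $U$, $\mathbf Eq_x(s)\to\partial_xF(\xi)$ as $s\to\infty$. At $\xi=0$ the process is stationary, and $\mathbf E|q_x|^j\le j^{j/2}$ by the Brascamp--Lieb inequality \cite{BL}.

For a labelled list $I$ of sites, let $D_I$ be the derivative of $q$ with respect to the corresponding components of $\xi$. Put $\mathcal D=\partial_s+\Omega^2+3\lambda q^2$. If $I$ is a single site, $\mathcal DD_I$ is the indicator of that site. For $|I|\ge2$,
$$
\mathcal DD_I=-6\lambda q\sum D_{I_1}D_{I_2}-6\lambda\sum D_{I_1}D_{I_2}D_{I_3},
$$
with sums over the partitions of $I$ into two and three parts. By the maximum principle, the propagator of $\mathcal D$ has nonnegative entries bounded by those of $e^{-s\Omega^2}$. The rows of the latter sum to $e^{-s}$.

Solve these equations recursively, and sum $|D_I|$, evaluated at $x$, over the positions of the $k-1$ sites of $I$. The result is bounded by a sum over rooted trees with $k-1$ labelled leaves, in which each vertex has two or three children. There are at most $(Ck)^k$ such trees. Each vertex carries a factor $6\lambda$, and each vertex with two children also a factor $|q|$. The positions and times of the vertices are integrated against a deterministic measure of mass at most one. By H\"older's inequality, the expectation at $\xi=0$ is at most $\lambda(Ck)^{Ck}$ for $k\ge3$.

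For fixed $N$, the same argument bounds all derivatives uniformly in $s$ and locally uniformly in $\xi$. They therefore converge to the derivatives of $\partial_xF$, which proves the bound on $\mathcal C_k$. For $k=2$, one application of Duhamel's formula bounds the $\ell^1$ norm of $\mathcal C_2-\Omega^{-2}$ by $3\lambda$. The resolvent identity gives the same bound for $\Omega^{-2}-\omega_\lambda^{-2}$.\qed

\end{document}
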